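\documentclass[a4paper,12pt]{amsart}
\usepackage{amssymb}
\usepackage[all]{xy}
\def\FA{\mathfrak{A}}\def\FU{\mathfrak{U}}\def\Gg{\mathfrak{g}}
\def\CK{\mathcal{K}}\def\CL{\mathcal{L}}\def\CT{\mathcal{T}}
\def\CV{\mathcal{V}}\def\CW{\mathcal{W}}
\def\Bk{\mathbf{k}}\def\BZ{\mathbf{Z}}\def\un{\mathbf{1}}
\def\eps{\varepsilon}\def\iso{\xrightarrow{\sim}}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\End}{End}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}

\begin{document}
\title{Braid relations in $2$-Kac-Moody algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that Rickard complexes satisfy the braid relations in the
$2$-Kac-Moody algebra of an arbitrary Cartan matrix, as conjectured by Chuang
and Rouquier. In the symmetrizable case, we also lift Lusztig's symmetries to
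self-equivalences of the homotopy category of that $2$-category.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A Kac-Moody algebra $\Gg$ acts on a category through the $2$-category $\FA$
of Rouquier \cite{Rou} and of Khovanov and Lauda \cite{KhLa}. A central result
of \cite{Rou} says that integrable actions on abelian categories can be
recognized from an action of quiver Hecke algebras and from the Grothendieck
group \cite[Theorem 5.27]{Rou}. In return one obtains derived equivalences:
each simple reflection lifts to a complex $\Theta_s$, the Rickard complex,
which is invertible on every integrable $2$-representation
\cite[Theorem 5.18]{Rou}. That conclusion concerns one simple root at a time.
Chuang and Rouquier conjectured that the $\Theta_s$ satisfy the braid
relations \cite[Conjecture 5.19]{Rou}.

\smallskip
In this paper, we prove the conjecture (Theorem \ref{th:braid}). The Cartan
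matrix, the parameters and the base ring are arbitrary. Moreover, the relations
$$\Theta_s\Theta_t\Theta_s\cdots\cong\Theta_t\Theta_s\Theta_t\cdots$$
are homotopy equivalences between complexes of $1$-arrows of $\FA$ itself,
before any $2$-representation is chosen. In particular, the hypotheses of
Rouquier's $K_0$-criterion yield an action of the whole braid group on the
derived category (Corollary \ref{co:K0}).

The braid group also acts on the quantum group, by Lusztig's symmetries. For
every symmetrizable Cartan matrix, we lift these to self-equivalences $\CT_s$
of the bounded homotopy category of the graded version of $\FA$. They are
characterized by isomorphisms $\Theta_sY\cong\CT_s(Y)\Theta_s$, and they satisfy
the braid relations (Theorems \ref{th:T} and \ref{th:braid}).

\medskip
Here is the plan. The results we use are stated in \S\ref{se:prelim}.
In \S\ref{se:rankone} and \S\ref{se:Et}, we move the generators of $\FA$ across
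$\Theta_s$. The idea is to place $\Theta_s$ in a family of complexes $\Omega_c$,
contractible for $c<0$, and to filter $E_t\Omega_c$ by products of
$\Omega$'s and Serre complexes. The complex $\Theta_s$ is unbounded, but a
degree estimate shows that multiplication by $\Theta_s$ is fully faithful on
bounded complexes (\S\ref{se:quot}). This gives $\CT_s$. In \S\ref{se:ranktwo},
we follow a simple root vector through a rank two root system, and the braid
relations are deduced in \S\ref{se:main}. Over a field and on the Tits cone,
hence always in finite type, we show in \S\ref{se:coh} that the isomorphisms
can be chosen coherently. We do not prove coherence in general.

\medskip
The closest earlier result is that of Cautis and Kamnitzer \cite{CaKa}, who
proved the conjecture on integrable $2$-representations in simply laced type,
over a field. They mention an independent proof by Rouquier, of which we know
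no written account. To our knowledge, the relations of length four and six have
remained open. The strategy of conjugating $E_s$ first, and then recovering
$\Theta_s$ as a unique convolution, comes from \cite{CaKa}.

In simply laced type, Abram, Lamberto-Egan, Lauda and Rose \cite{ALLR} wrote
down $2$-functors from $\FA$ to its homotopy category that lift Lusztig's
symmetries, and McNamara \cite{Mc} obtained reflection functors for quiver
Hecke algebras from Rickard complexes. Reflection functors now exist in all
symmetrizable types, by work of Kashiwara, Kim, Oh and Park and of Murata
\cite{Mu}, and Murata proved that they satisfy the braid relations. They concern
one half of $\FA$, and the existence of symmetries of the whole homotopy category
is listed as an open problem in \cite{Mu}. For $\mathfrak{sl}_2$, the
approximation of $\FA$ by integrable $2$-representations is due to Beliakova and
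Lauda \cite{BeLa} and to Vera \cite{Ve1}, who used it to commute $\Theta$ with
$E$. The higher Serre complexes of \S\ref{se:Serre} are due to Sto\v si\'c
\cite{St} and Vera \cite{Ve2}.

\section{Preliminaries}\label{se:prelim}

\subsection{Notations and conventions}
We fix a Cartan matrix $(a_{st})_{s,t\in I}$, with $I$ finite, and a root datum
with Weyl group $W$. We put $m_{st}=-a_{st}$ and
$\lambda_s=\langle\alpha_s^\vee,\lambda\rangle$. Let $\FA$ be the $2$-category
of \cite[\S4.1.3]{Rou}. It is linear over the ring $\Bk$ generated over $\BZ$ by
the indeterminate coefficients of the polynomials
$$Q_{st}(u,v)=t_{st}u^{m_{st}}+t_{ts}v^{m_{ts}}+
\sum_{p<m_{st},\,q<m_{ts}}t_{s,t,p,q}u^pv^q=Q_{ts}(v,u)$$
and by the $t_{st}^{-1}$ (if $m_{st}=0$, then $Q_{st}=t_{st}=t_{ts}$). Its
$1$-arrows are the \emph{words} in the $E_s$ and $F_s$. It has $2$-arrows
$x\in\End(E_s)$, called dots, and crossings $\tau_{st}:E_sE_t\to E_tE_s$, subject
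to the quiver Hecke relations, as well as adjunctions $\eps:E_sF_s\to\un$ and
$\eta:\un\to F_sE_s$. For $s\neq t$, the mate $\sigma:E_sF_t\to F_tE_s$ of
$\tau_{ts}$ is invertible.

\smallskip
Until \S\ref{se:main}, we work in the following \emph{graded setting}. The
Cartan matrix is symmetrized by positive integers $d_s$. The base is a
commutative $\Bk$-algebra $k=\bigoplus_{n\ge0}k_n$ over which $Q_{st}$ is
homogeneous of degree $2d_sm_{st}$, for $\deg u=2d_s$ and $\deg v=2d_t$. We have
$$\deg x=2d_s,\quad \deg\tau_{st}=-d_sa_{st},\quad
\deg\eta\un_\lambda=d_s(1+\lambda_s),\quad\deg\eps\un_\lambda=d_s(1-\lambda_s).$$
Let $\FU$ be the closure of $\FA\otimes_\Bk k$ under grading shifts
$\langle n\rangle$, finite sums and summands. We write $\Hom$ for arrows of
degree $0$ and $\Hom^\bullet$ for the graded space of all arrows. Grading shifts
are usually omitted.

We denote by $\CK^+$ and $\CK^b$ the homotopy categories of bounded below and of
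bounded complexes of $1$-arrows of $\FU$. The sign $\cong$ denotes an
isomorphism in $\CK^+$. The sign $\simeq$ allows a grading shift, and $\sim$ allows
a cohomological shift as well. These shifts may depend on the weight.

\subsection{The $2$-category}
We use the following results.

\smallskip\noindent
(P1) \cite{Br}. There is a second adjunction $\eta':\un\to E_sF_s$,
$\eps':F_sE_s\to\un$, with $\deg\eta'\un_\lambda=d_s(1-\lambda_s)$ and
$\deg\eps'\un_\lambda=d_s(1+\lambda_s)$. For $s\ne t$, the mate of
$\sigma^{-1}:F_sE_t\to E_tF_s$ under this adjunction is a unit multiple of
$\tau_{ts}$.

\smallskip\noindent
(P2) \cite[Proposition 3.11]{KhLa}, and \cite[\S8]{BrEl} for general rings and
parameters. The $k$-algebra $\End^\bullet(\un_\lambda)$ is generated by elements
of positive degree. Let $X,Y$ be words with source $\lambda$. For each matching
of their letters, choose a diagram in which no strand crosses itself and no two
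strands cross twice. These diagrams, with dots added, span $\Hom^\bullet(X,Y)$
over $\End^\bullet(\un_\lambda)$.

\smallskip\noindent
(P3) \cite[\S4.2.1]{Rou}. There is an involution $D$ of $\FU$ that reverses the
composition of $1$-arrows, exchanges $E_s$ and $F_s$, and fixes weights, $\eta$
and $\eps$. If $Y^\vee$ denotes the right dual of $Y$, then $\psi(Y)=D(Y^\vee)$
preserves the composition of $1$-arrows and reverses $2$-arrows. It fixes $E_s$
and $x$, and it sends $\tau_{st}$ to $\tau_{ts}$.

\smallskip\noindent
(P4) \cite{KaKa,We}. Let $k$ be a field and $\Lambda$ a dominant weight, the
simple roots being linearly independent. There is an integrable graded
$2$-representation $\CL(\Lambda)$ whose Grothendieck group is the integral form of
the simple $U_v(\Gg)$-module of highest weight $\Lambda$. The category
$\CL(\Lambda)_\Lambda$ is that of finite-dimensional graded vector spaces.

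\subsection{Divided powers}
Fix $s\in I$ and put $E=E_s$, $F=F_s$ and $T=\tau_{ss}$. The nil affine Hecke
algebra acts on $E^n$. We define $E^{(n)}$ as the cokernel of
$(T_1,\ldots,T_{n-1}):(E^n)^{\oplus(n-1)}\to E^n$, and we put $E^{(n)}=0$ for $n<0$.
This cokernel is split, hence preserved by additive functors. The element
$T_{w_0}$ identifies it with the common kernel of the $T_i$. So we have
associative \emph{merges} and coassociative \emph{splits}
$$\mu:E^{(a)}E^{(b)}\to E^{(a+b)},\qquad\Delta:E^{(a+b)}\to E^{(a)}E^{(b)}.$$
Identities between these maps can be checked over $\Bk$ in the faithful
polynomial representation \cite[Proposition 3.12]{Rou}. There, $E^{(n)}$
corresponds to symmetric polynomials, $\Delta$ is an inclusion, and merging a
single strand is, up to sign, $f\mapsto\sum_if_i/\prod_{j\ne i}(x_i-x_j)$, where
$f_i$ is $f$ with $x_i$ as the variable of that strand. For two strands, we have
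$\Delta\mu=T$ and $\mu\Delta=0$. The maps $\beta_i=\mu\circ(x^iE^{(b)})$ give an
isomorphism
\begin{equation}\label{eq:beta}
(\beta_0,\ldots,\beta_b):EE^{(b)}\iso(E^{(b+1)})^{\oplus(b+1)}.
\end{equation}
Crossing a strand of colour $t\neq s$ commutes with $\mu$ and $\Delta$.

The same applies to $F$, whose merges are the mates of the splits of $E$. We
normalize the gradings so that $E^{(n)}$ and $F^{(n)}$ lift the quantum divided
powers.

Let $\delta_i:F^{(a)}E^{(b)}\to F^{(a+1)}E^{(b+1)}$ insert $(Fx^i)\circ\eta$ in the
middle and merge on both sides. We have $\delta_0^2=0$, since $\mu\Delta=0$. Let
$\kappa_i:EF^{(a)}\to F^{(a-1)}$ split off the leftmost $F$ and apply
$\eps\circ(x^iF)$. We denote also by $\sigma:E^{(b)}F^{(a)}\to F^{(a)}E^{(b)}$ the
map induced by the mate of the crossing of $a$ strands with $b$ strands. For
$b=1$, it is
\begin{equation}\label{eq:sigma}
\sigma=(\eps F^{(a)}E)\circ(E\chi E)\circ(EF^{(a)}\eta),\quad\text{where }
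\chi=\Delta\mu:F^{(a)}F\to FF^{(a)}.
\end{equation}

\smallskip\noindent
(P5) \cite[Lemma 4.12]{Rou}; see also \cite[Theorem 5.9]{KLMS}.
\begin{itemize}
\item[(i)] If $n=a-b-\lambda_s\ge0$, the maps
$\delta_{i_1}\cdots\delta_{i_r}\sigma$ give an isomorphism
$$\bigoplus_{r\ge0}\ \bigoplus_{0\le i_1<\cdots<i_r<n}E^{(b-r)}F^{(a-r)}\un_\lambda
\iso F^{(a)}E^{(b)}\un_\lambda.$$
\item[(ii)] If $n=\lambda_s-a+1\ge0$, we have an isomorphism
$$(\sigma,\kappa_0,\ldots,\kappa_{n-1}):EF^{(a)}\un_\lambda\iso
F^{(a)}E\un_\lambda\oplus(F^{(a-1)}\un_\lambda)^{\oplus n}.$$
\end{itemize}
To read (i) in \cite{Rou}, take coinvariants under the finite nil Hecke algebras
and replace monomial symmetric functions by Schur functions. Statement (ii) is the
image of the case $a=1$ of (i) under the Chevalley involution.

\subsection{Complexes}
Given $c\in\BZ$, let $\Omega_c\un_\lambda$ be the complex with differential
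$\delta_0$ and with terms
$$\Omega_c^b\un_\lambda=F^{(\lambda_s-c+b)}E^{(b)}\un_\lambda.$$
The \emph{Rickard complex} is $\Theta=\Theta_s=\Omega_0$. Its differential has
degree $d_s$, and we shift its term of degree $b$ by $bd_s$ to compensate. Note that
$D(\Omega_c)\sim\Omega_c$.

\smallskip\noindent
(P6) \cite[Theorem 6.4]{ChRou}, \cite[Theorem 5.18]{Rou}. If $\CV$ is an
idempotent complete integrable $2$-representation, then $\Theta_s$ induces a
self-equivalence of $K^b(\CV)$.

\smallskip
We will use two elementary facts. First, consider a filtration of a complex that
is finite and split in each degree. If the subquotients are contractible, so is
the complex: lifting their contractions to a map $h$ makes $dh+hd$ unipotent in
each degree. Second, consider towers of complexes of abelian groups with
surjective transition maps. By Milnor's exact sequence,
$H^0(\varprojlim)\to\varprojlim H^0$ is onto, and a levelwise quasi-isomorphism
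of such towers induces a quasi-isomorphism of their limits.

\section{Lusztig's symmetries}

\subsection{Rank one}\label{se:rankone}
\begin{lemma}\label{le:neg}
The complex $\Omega_c$ is contractible for $c<0$.
\end{lemma}

\begin{proof}
Apply (P5)(i) with $n=-c\ge1$. The differential kills the summands that involve
$\delta_0$. It maps the other summands isomorphically onto the summands of the next
term that involve $\delta_0$.
\end{proof}

Merging on the left is a morphism of complexes $F\Omega_1\to\Theta$. Let
$\iota:\Omega_1\to E\Theta$ be its mate, defined using $\eta'$.

\begin{lemma}\label{le:iota}
The map $\iota$ is a homotopy equivalence, and $E\Theta\sim\Theta F$.
\end{lemma}

\begin{proof}
Fix the source $\lambda$. Put $a=\lambda_s+b$ and $\nu=\lambda+b\alpha_s$, so that
$\nu_s=a+b$. By (P5)(ii) at the weight $\nu$, we have
\begin{equation}\label{eq:dec}
(\sigma,\kappa_0,\ldots,\kappa_b):(E\Theta)^b\iso
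F^{(a)}EE^{(b)}\oplus(\Omega_1^b)^{\oplus(b+1)}.
\end{equation}

We first show that $\iota$ is an isomorphism onto the last summand. It is induced
by the mate $\iota:F^{(a-1)}\un_\nu\to EF^{(a)}\un_\nu$ of $\mu$. Let $j$ be the
inclusion of the last summand of $EF^{(a)}\un_\nu$. In $\kappa_b\iota$, the cup
and the cap both have degree $(a-b-1)d_s$, the map $\Delta\mu$ has degree
$-2(a-1)d_s$, and the dots have degree $2bd_s$. So $\kappa_b\iota$ has degree $0$,
and $\deg j=\deg\iota$. By (P2), the component of degree $\deg\mu$ of
$\Hom^\bullet(FF^{(a-1)},F^{(a)})$ is $k_0\mu$. Hence $j=z\iota$ for some
$z\in k_0$. Since $z\kappa_b\iota=1$, the scalar $z$ acts invertibly on
$F^{(a-1)}\un_\nu$, and our assertion follows.

It remains to show that the cokernel of $\iota$ is contractible. In the polynomial
representation, the formula for merges gives
$$(x^iF^{(a)})\circ\chi-\chi\circ(F^{(a)}x^i)=
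\pm\sum_{p+q=i-1}(F\mu)\circ(x^qF^{(a-1)}x^p)\circ(\Delta F).$$
Together with (\ref{eq:sigma}), this shows that the differential $d$ of $E\Theta$
satisfies
$$\kappa_id=\beta_i\sigma\pm\sum_{p+q=i-1}\delta_p\kappa_q.$$
The term of degree $b$ of the cokernel is $Y^b\oplus Y'^b$, where
$Y^b=F^{(a)}EE^{(b)}$ and $Y'^b=(\Omega_1^b)^{\oplus b}$ has coordinates
$\kappa_0,\ldots,\kappa_{b-1}$. The component $Y^b\to Y'^{b+1}$ of the differential
is $(\beta_0,\ldots,\beta_b)$, which is invertible by (\ref{eq:beta}). So the
cokernel is contractible.

Applying $D$, we obtain $\Omega_1\sim\Theta F$.
\end{proof}

\subsection{Serre complexes}\label{se:Serre}
Fix $t\neq s$. Put $G=E_t$, $m=m_{st}$ and $\tau=\tau_{st}:EG\to GE$. Let
$R:E^{(p)}GE^{(q)}\to E^{(p-1)}GE^{(q+1)}$ split off the rightmost strand of
$E^{(p)}$, move it across $G$ and merge it with $E^{(q)}$. Let
$L:E^{(b)}E^{(p)}\to E^{(b+1)}E^{(p-1)}$ split off the leftmost strand of $E^{(p)}$
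and merge it with $E^{(b)}$. We have $R^2=0$ and $L^2=0$. We put
$$S_n=\bigl(E^{(n)}G\xrightarrow{R}E^{(n-1)}GE\xrightarrow{R}\cdots
\xrightarrow{R}GE^{(n)}\bigr),\qquad S'_1=\bigl(GE\xrightarrow{\tau_{ts}}EG\bigr),$$
both starting in degree $0$. Note that $\psi(S_1)\sim S_1'$.

The next lemma is known over a field \cite{St,Ve2}. We give a proof that works over
any ring.

\begin{lemma}\label{le:Serre}
The complex $S_n$ is contractible for $n>m$. The complex
$(\bigoplus_{b+p=n}E^{(b)}E^{(p)},L)$ is contractible for $n>0$.
\end{lemma}

\begin{proof}
Let $h:E^{(p)}GE^{(q)}\to E^{(p+1)}GE^{(q-1)}$ be defined like $R$, in the opposite
direction and with $n-1-m$ dots on the moving strand. We use the polynomial
representation in which $\tau_{st}$ only relabels the variables, while $\tau_{ts}$
also multiplies by $Q_{st}$. The term $E^{(p)}GE^{(q)}$ corresponds to
$\mathfrak S_n$-equivariant families $(f_A)$ of polynomials in
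$x_1,\ldots,x_n,y$, indexed by the subsets $A\subset\{1,\ldots,n\}$ of size $p$. Let
$B$ be the complement of $A$ and let $g(x)=x^{n-1-m}Q_{st}(x,y)$. Up to signs
depending only on $p$, which we may discard, we have
$$(Rf)_A=\sum_{i\in B}\frac{f_{A\cup i}}{\prod_{j\in B\setminus i}(x_i-x_j)},\qquad
(hf)_A=\sum_{i\in A}\frac{g(x_i)f_{A\setminus i}}{\prod_{j\in A\setminus i}(x_i-x_j)}.$$
For $i\in B$ and $i'\in A$, the coefficients of $f_{(A\cup i)\setminus i'}$ in
$(Rhf)_A$ and in $(hRf)_A$ are opposite. So
$$Rh+hR=\sum_{i=1}^n\frac{g(x_i)}{\prod_{j\neq i}(x_i-x_j)}=t_{st},$$
because $g$ has degree $n-1$ and leading coefficient $t_{st}$. The second assertion
follows from the same computation, with left and right exchanged, without $G$, and
with $g=x^{n-1}$.
\end{proof}

\subsection{Commutation with $E_t$}\label{se:Et}
\begin{prop}\label{pr:comm}
We have $\Theta S_m\simeq G\Theta$. If $m\ge1$, we have
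$\Theta S_{m-1}\simeq S_1'\Theta$.
\end{prop}

\begin{proof}
Fix the source $\lambda$ and let $c\in\{0,1\}$. Put
$$Z_c=\bigoplus F^{(a)}E^{(b)}E^{(p)}GE^{(q)}\un_\lambda,$$
where the sum is over $p+q\le m$ and $a=\lambda_s-c+b+p+q$. The summand shown is
placed in degree $b+q$, so each degree has finitely many summands. The operators
$\delta_0$, $L$ and $R$ act on the factors $F^{(a)}E^{(b)}$, $E^{(b)}E^{(p)}$ and
$E^{(p)}GE^{(q)}$ respectively. They commute, by associativity of $\mu$ and
coassociativity of $\Delta$. So $\delta_0+(-1)^b(R-L)$ is a differential on $Z_c$.

\smallskip
$\bullet$ We first compare $Z_c$ with $G\Omega_c$. The isomorphisms
$\sigma:GF^{(a)}\iso F^{(a)}G$ are compatible with merges, and
$(\sigma E)\circ(G\eta)=(F\tau)\circ(\eta G)$. They identify $G\Omega_c$ with the
complex with terms $F^{(a)}GE^{(N)}$ whose differential inserts $\eta$ on the left
of $G$, moves the new $E$ across $G$, and merges on both sides. Define
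$\epsilon_c:Z_c\to G\Omega_c$ to be zero if $p>0$. If $p=0$, it moves $E^{(b)}$
across $G$ and merges it with $E^{(q)}$. By associativity, $\epsilon_c$ commutes
with $\delta_0$ and $\epsilon_c\circ(R-L)=0$. So it is a morphism of complexes.

We claim that $\epsilon_c$ is a homotopy equivalence. Filtering by $a$, it is enough
to show that $B_N^{\le m}\to GE^{(N)}[-N]$ is one for each $N$. Here
$$B_N=\Bigl(\bigoplus_{b+p+q=N}E^{(b)}E^{(p)}GE^{(q)},\ (-1)^b(R-L)\Bigr)$$
and $B_N^{\le m}$ is the subcomplex where $p+q\le m$. The quotient
$B_N/B_N^{\le m}$ is filtered by the $E^{(N-n)}S_n$ with $n>m$, so it is
contractible by Lemma \ref{le:Serre}. Next, filter $B_N$ by $q$. By the same lemma,
all subquotients are contractible, except for the subcomplex $GE^{(N)}[-N]$. The map
$B_N\to GE^{(N)}[-N]$ is the identity on that subcomplex. This proves the claim.

\smallskip
$\bullet$ We now filter $Z_c$ by $n=p+q$. The target $\nu$ of $S_n\un_\lambda$
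satisfies $\nu_s=\lambda_s+2n-m$, hence $a-b=\nu_s-(c+n-m)$. So the subquotients are
$$\Omega_{c+n-m}S_n,\qquad 0\le n\le m.$$
Let $\pi_c:Z_c\to\Omega_cS_m$ be the projection onto the top one. By Lemma
\ref{le:neg}, $\pi_0$ is a homotopy equivalence, which proves the first assertion.
By the same lemma, $\ker\pi_1\simeq\Theta S_{m-1}$.

\smallskip
$\bullet$ Merging on the left is a morphism of complexes $FZ_1\to Z_0$. Let
$j:Z_1\to EZ_0$ be its mate. Let $\tau':GE\to EG$ be the mate of $\sigma^{-1}$, so
that $(E\sigma^{-1})\circ(\eta'G)=(\tau'F)\circ(G\eta')$. This identity and the
compatibility of $\sigma$ with merges give a commutative diagram
$$\xymatrix@C=4pc{
GE\Theta\ar[d]_{\tau'\Theta}&Z_1\ar[l]_-{(G\iota)\circ\epsilon_1}\ar[r]^-{\pi_1}\ar[d]^j&
\Omega_1S_m\ar[d]^{\iota S_m}\\
EG\Theta&EZ_0\ar[l]^-{E\epsilon_0}\ar[r]_-{E\pi_0}&E\Theta S_m}$$
By Lemma \ref{le:iota} and the previous steps, all arrows other than $\tau'\Theta$,
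$j$ and $\pi_1$ are homotopy equivalences. So $\pi_1$ and $\tau'\Theta$ have
isomorphic cones. By (P1), $\tau'$ is a unit multiple of $\tau_{ts}$, and we obtain
$\Theta S_{m-1}\simeq S'_1\Theta$.
\end{proof}

\subsection{Integrable quotients}\label{se:quot}
Fix a weight $\lambda$ and let $N\ge1$. Consider the category of $1$-arrows of $\FU$
with source $\lambda$. Let $\CW_N$ be the idempotent completion of its quotient by
the $2$-arrows that factor through sums of objects $ZE_s^N\un_\lambda$ and
$ZF_s^N\un_\lambda$, where $s\in I$ and $Z$ is arbitrary. Left multiplication makes
$\CW_N$ a $2$-representation.

\begin{lemma}\label{le:stab}
The $2$-representation $\CW_N$ is integrable. Given $1$-arrows $X,Y$ with source
$\lambda$, the map $\Hom(X,Y)\to\Hom_{\CW_N}(X,Y)$ is bijective for $N\gg0$.
\end{lemma}

\begin{proof}
For $n>m$, the first term of the contractible complex $S_n$ is a summand of the
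second. By induction, $E^nG$ is a summand of a sum of copies of $E^mGE^{n-m}$. Also,
$E^nF_t\simeq F_tE^n$, and $E^nF$ is a summand of a sum of copies of $FE^n$ and
$E^{n-1}$. So, for every word $X$ and for $n\gg0$, the word $E^nX$ is a summand of a
sum of words ending with $E^N$. The same holds for $F$, using the other end of $S_n$
and the involution $D$. This proves integrability.

For the second assertion, we may take words $X,Y$. We must show that the degree of a
non-zero homogeneous $f:X\to Y$ that factors through some $ZE^N\un_\lambda$ tends to
infinity with $N$; the case of $F^N$ is symmetric. Using the two adjunctions, we write
$f$ as a composition
$$X\xrightarrow{X\eta_N}XF^NE^N\xrightarrow{hE^N}YF^NE^N\xrightarrow{Y\eps'_N}Y$$
with $h:XF^N\to YF^N$. The iterated unit $\eta_N$ and counit $\eps'_N$ both have
degree $d_sN(N+\lambda_s)$.

Consider a diagram from (P2) for $\Hom^\bullet(XF^N,YF^N)$. The strands that meet
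neither $X$ nor $Y$ run from the lower $F^N$ to the upper one. Their mutual crossings
contribute at least $-d_sN(N-1)$ to the degree. The number of other strands is bounded
independently of $N$. They account for $O(N)$ crossings, each of bounded degree, and
for a bounded number of cups and caps, each of degree $O(N)$. Therefore
$\deg h\ge-d_sN^2-O(N)$, and $\deg f\ge d_sN^2-O(N)$.
\end{proof}

\begin{prop}\label{pr:ff}
\begin{itemize}
\item[(a)] A morphism of $\CK^+$ between complexes with source $\lambda$ is invertible
if it is a homotopy equivalence over every $\CW_N$.
\item[(b)] Let $\Phi$ be a product of Rickard complexes. The functors
$Y\mapsto\Phi Y$ and $Y\mapsto Y\Phi$ from $\CK^b$ to $\CK^+$ are fully faithful.
\end{itemize}
\end{prop}

\begin{proof}
Products commute with limits. So, by Lemma \ref{le:stab}, the $\Hom$-complex between
two complexes over $\FU$ is the limit of the $\Hom$-complexes over the $\CW_N$. The
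transition maps are onto.

In (a), the endomorphism complex of the cone is a limit of acyclic complexes, so it is
acyclic. In (b), multiplication by $\Phi$ on the left induces quasi-isomorphisms on
$\Hom$-complexes over each $\CW_N$ by (P6), hence in the limit. The case of right
multiplication follows by applying $D$.
\end{proof}

\subsection{Conjugation}
\begin{thm}\label{th:T}
There is a self-equivalence $\CT_s$ of the $2$-category $\CK^b$, acting on weights by
the reflection $s$ and triangulated on $\Hom$-categories, together with isomorphisms
$$\Theta_sY\cong\CT_s(Y)\Theta_s$$
that are natural in $Y$ and compatible with composition. For $t\ne s$ and $m=m_{st}$,
we have
$$\CT_s(E_s)\sim F_s,\qquad\CT_s(F_s)\sim E_s,\qquad
\CT_s(E_t)\sim\bigl(E_tE_s^{(m)}\to\cdots\to E_s^{(m)}E_t\bigr),$$
where the last complex is $\psi(S_m)$, and $\CT_s(F_t)\sim D(S_m)$. Moreover, if
$\CT_s(Y)\sim Y'$, then $\CT_s(\psi Y')\sim\psi Y$.
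\end{thm}

Up to signs and powers of $v$, these are Lusztig's formulas \cite[37.1.3]{Lu}.

\begin{proof}
Consider the category of triples $(Y,Y',u)$ with $Y,Y'\in\CK^b$ and
$u:\Theta Y\iso Y'\Theta$. Triples can be composed, and the two projections to $\CK^b$
respect composition. Both are fully faithful, by Proposition \ref{pr:ff}(b). Their
essential images are therefore closed under shifts, cones, composition and, since
$\CK^b$ is idempotent complete, summands. If both images contain the generators, both
projections are equivalences, and we define $\CT_s$ by $Y\mapsto Y'$.

Write $Y\leadsto Y'$ if $\Theta Y\sim Y'\Theta$. Applying $D$, we see that
$Y\leadsto Y'$ implies $D(Y')\leadsto D(Y)$. It also implies
$Y^\vee\leadsto Y'^\vee$. Indeed, $u^{-1}$ has a mate
$\Theta Y^\vee\to Y'^\vee\Theta$. This mate is invertible on $K^b(\CW_N)$, where
$\Theta$ is an equivalence and $Y^\vee$, $Y'^\vee$ are right adjoint to $Y$, $Y'$. So
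it is invertible by Proposition \ref{pr:ff}(a).

We have $F\leadsto E$ by Lemma \ref{le:iota} and $S_m\leadsto E_t$ by Proposition
\ref{pr:comm}. The two rules above give
$$E\leadsto F,\qquad S_m^\vee\leadsto F_t,\qquad F_t\leadsto D(S_m),\qquad
E_t\leadsto\psi(S_m).$$
So every generator lies in both images. The last assertion is the combination of the
two rules.
\end{proof}

\section{Braid relations}

\subsection{Rank two}\label{se:ranktwo}
Assume that $I=\{s,t\}$ and that $\Gg$ has finite type. We choose the labels so that
$m_{ts}\le1$ and $m=m_{st}\le3$. The order $n_{st}$ of $st$ in $W$ is $2,3,4,6$ for
$m=0,1,2,3$. The universal ring $k=\Bk$ belongs to the graded setting, with
$\deg t_{s,t,p,0}=2d_s(m-p)>0$. Its component of degree zero is the domain
$k_0=\BZ[t_{st}^{\pm1},t_{ts}^{\pm1}]$. Let $K$ be the fraction field of $k_0$, viewed
as a $k$-algebra by killing the elements of positive degree. We keep the notation
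$E=E_s$ and $G=E_t$.

The identity of a word has zero annihilator in $k_0$. Indeed, the corresponding
monomial acts non-trivially on some finite-dimensional simple $U_v(\Gg)$-module
\cite[\S23.3]{Lu}. So the word acts non-trivially on some $\CL(\Lambda)$ over $K$.

\smallskip
Define a morphism of complexes $\phi:ES_1\to S_1E$ by
$$\phi^0=(E\tau)\circ(TG):EEG\to EGE,\qquad\phi^1=(GT)\circ(\tau E):EGE\to GEE.$$

\begin{lemma}\label{le:phi}
Assume $m\ge1$. The lowest non-zero component of $\Hom^\bullet_{\CK^b}(ES_1,S_1E)$ is
a free $k_0$-module with basis $\phi$. The cone of $\phi$ is a shift of
$S_2\oplus S_2\langle2d_s\rangle$.
\end{lemma}

\begin{proof}
By (P2), $\Hom^\bullet(EEG,EGE)$ vanishes below the degree of $\phi^0$ and is spanned
over $k_0$ by $\phi^0$ in that degree. The same holds for $\phi^1$. A pair
$(z_0\phi^0,z_1\phi^1)$ is a morphism of complexes if and only if $z_0-z_1$ kills
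$$(\tau E)\circ(E\tau)\circ(TG):EEG\to GEE.$$
This map is the crossing $E^{(2)}G\to GE^{(2)}$, preceded by a split epimorphism and
followed by a split monomorphism. That crossing is a mate of the isomorphism
$GF^{(2)}\iso F^{(2)}G$, so its annihilator in $k_0$ is zero. Hence $z_0=z_1$, and
$z\phi\neq0$ for $z\ne0$. A homotopy in this degree would be an endomorphism of $EGE$
of degree $-2d_s$. It vanishes by (P2), since the two matchings have degrees $0$ and
$2(m-1)d_s$. This proves the first assertion.

Omitting identity strands, the cone is
$$EEG\xrightarrow{z\mapsto(\tau z,\,\tau Tz)}EGE\oplus EGE
\xrightarrow{(u,u')\mapsto T\tau u-\tau u'}GEE.$$
Let $x_L$ and $x_R$ be the dots on the left and right copies of $E$, so that
$Tx_L-x_RT=e$ with $e=\pm1$. Since $T=\Delta\mu$ and $T\Delta=0$, the triples
$$\bigl(\Delta,\ u\mapsto(u,0),\ \Delta\bigr)\quad\text{and}\quad
\bigl(x_L\Delta,\ u\mapsto(x_Lu,eu),\ x_R\Delta\bigr)$$
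are morphisms from $S_2=(E^{(2)}G\xrightarrow{\tau\Delta}EGE\xrightarrow{\mu\tau}GE^{(2)})$
to the cone. Their sum is invertible in each degree.
\end{proof}

Let $\Phi=\cdots\Theta_t\Theta_s\Theta_t$ and $\CT=\cdots\CT_t\CT_s\CT_t$, each with
$n_{st}-1$ factors. Put $s'=t$ if $m=1$, and $s'=s$ otherwise.

\begin{prop}\label{pr:root}
We have $\CT(E_s)\sim E_{s'}$.
\end{prop}

\begin{proof}
If $m=0$, this is Proposition \ref{pr:comm} with $s$ and $t$ exchanged. Assume $m\ge1$.
Proposition \ref{pr:comm}, applied to $t$ and then to $s$, gives
\begin{equation}\label{eq:moves}
\CT_t(S_1')\simeq E,\qquad\CT_t(E)\simeq S_1,\qquad
\CT_s(S_m)\simeq G,\qquad\CT_s(S_{m-1})\simeq S_1'.
\end{equation}
If $m=1$, we obtain $\CT_s\CT_t(E)\simeq G$. If $m=2$, we obtain
$\CT_t\CT_s\CT_t(E)\simeq\CT_t(S'_1)\simeq E$.

Assume $m=3$. The last assertion of Theorem \ref{th:T} turns
$\CT_s(S_2)\simeq S_1'$ into $\CT_s(S_1)\sim\psi(S_2)$. Applying $\psi$ to Lemma
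\ref{le:phi}, we obtain a basis $\phi'$ of the lowest component of
$\Hom^\bullet(S_1'E,ES_1')$. Its cone is a sum of two shifts of $\psi(S_2)$. By
(\ref{eq:moves}), $\CT_t$ induces a homogeneous $k$-linear bijection
$$\Hom^\bullet(S_1'E,ES_1')\iso\Hom^\bullet(ES_1,S_1E).$$
It must send $\phi'$ to a unit multiple of $\phi$. Comparing cones, we find
$$\CT_t\bigl(\psi(S_2)\oplus\psi(S_2)\langle2d_s\rangle\bigr)\sim
S_2\oplus S_2\langle2d_s\rangle.$$
So the five factors of $\CT$ act successively as
$$E\mapsto S_1\mapsto\psi(S_2)\mapsto S_2\mapsto S_1'\mapsto E,$$
where the third step is known only after doubling. Hence $Y=\CT(E)$ satisfies
$Y\oplus Y\langle2d_s\rangle\sim E\oplus E\langle2d_s\rangle$.

By (P2), $\End(E\oplus E\langle2d_s\rangle)$ is a triangular matrix ring with diagonal
$k_0\times k_0$. Since $k_0$ is a domain, every idempotent other than $0$ and $1$ is
conjugate to one of the two coordinate projections. As $Y\neq0$, we deduce that
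$Y\sim E$.
\end{proof}

\begin{prop}\label{pr:rank2}
For every weight $\lambda$, we have
$\Phi\Theta_s\un_\lambda\cong\Theta_{s'}\Phi\un_\lambda$.
\end{prop}

\begin{proof}
We use primes for objects attached to $s'$. Let $w\in W$ correspond to $\Phi$. We have
$d_{s'}=d_s$ and $(w\nu)_{s'}=\nu_s$ for every $\nu$. We temporarily shift the
complexes $\Phi\un_\nu$, for $\nu\in\lambda+\BZ\alpha_s$, and modify $\CT$ accordingly,
so that $\CT(E\un_\nu)\cong E'\un_{w\nu}$ for all these $\nu$. This is possible by
Proposition \ref{pr:root}. Since $\CT$ preserves duals, there are isomorphisms
$\CT(F)\cong F'$ compatible with $\eta$ and $\eps$.

\smallskip
$\bullet$ By (P2), the component of degree $-2d_s$ of $\End^\bullet(E^2\un_\nu)$ is
$k_0T$, and likewise for $E'$. So $\CT(T)$ and $T'$ generate the same $k_0$-module.
Taking mates, the same holds on $F'^2$. Now, divided powers are the split cokernels of
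the $T_i$, and the differential of $\Theta$ is induced on these cokernels by $\eta$. We
obtain isomorphisms $\CT(\Theta^r)\cong\Theta'^r$ that commute with the differentials.

\smallskip
$\bullet$ Let $\Theta^{\le r}$ be the quotient of $\Theta\un_\lambda$ by its terms of
degree $>r$. There are distinguished triangles
$$\Theta^{r+1}[-r-1]\to\Theta^{\le r+1}\to\Theta^{\le r}\to\Theta^{r+1}[-r].$$
A morphism $\Theta'^{\le r}\to\Theta'^{r+1}[-r]$ is determined by its restriction to
the top term $\Theta'^r[-r]$. By induction on $r$, we obtain isomorphisms
$\CT(\Theta^{\le r})\cong\Theta'^{\le r}$ compatible with these triangles. They give
isomorphisms $\gamma_r:\Phi\Theta^{\le r}\iso\Theta'^{\le r}\Phi$ compatible with the
projections.

The $\Hom$-complex from $\Phi\Theta$ to $\Theta'\Phi$ is the limit of the
$\Hom$-complexes from $\Phi\Theta$ to the $\Theta'^{\le r}\Phi$, with surjective
transition maps. So there is a morphism $\gamma:\Phi\Theta\to\Theta'\Phi$ compatible
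with all the $\gamma_r$. Over $\CW_N$, it coincides with $\gamma_r$ for $r\gg0$. By
Proposition \ref{pr:ff}(a), it is invertible.

\smallskip
$\bullet$ Returning to the original $\Phi$, we have shown that
$\Phi\Theta_s\un_\lambda\sim\Theta_{s'}\Phi\un_\lambda$. It remains to see that the
shifts vanish. Let $\Lambda$ be the dominant weight in $W\lambda$ and consider
$\CL(\Lambda)$ over $K$. For $\nu\in W\Lambda$, let $v_\nu\in K_0(\CL(\Lambda))$ be the
extremal vector of weight $\nu$, obtained from $v_\Lambda$ by divided powers; it is well
defined by \cite[39.3.7]{Lu}. Let $V$ be an object of class $v_\nu$ and let $i\in I$.
The complex $\Theta_iV$ has a single non-zero term, in degree $r=\max(0,-\nu_i)$. That
term is an object of class $v_{i(\nu)}$, shifted by $rd_i$.

Both of our products correspond to reduced expressions of the longest element $w_0$.
So both send an object of class $v_\lambda$ to an object of class $v_{w_0\lambda}$,
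placed in degree $\sum_\beta r_\beta$ and shifted by $\sum_\beta r_\beta d_\beta$. Here
$\beta$ runs over the positive roots,
$r_\beta=\max(0,-\langle\beta^\vee,\lambda\rangle)$, and $d_\beta=d_i$ for
$\beta\in W\alpha_i$. Hence the shifts vanish.
\end{proof}

\subsection{The general case}\label{se:main}
We return to an arbitrary Cartan matrix, not necessarily symmetrizable. Let $\FA^i$ be
the additive and idempotent completion of $\FA$.

\begin{thm}\label{th:braid}
Let $s\neq t\in I$ be such that $st$ has finite order $n_{st}$. All products below have
$n_{st}$ factors.
\begin{itemize}
\item[(a)] For every weight $\lambda$, there is a homotopy equivalence
$$\Theta_s\Theta_t\Theta_s\cdots\un_\lambda\cong\Theta_t\Theta_s\Theta_t\cdots\un_\lambda$$
of complexes of $1$-arrows of $\FA^i$. In the graded setting, it has degree $0$.
\item[(b)] For every idempotent complete integrable $2$-representation $\CV$ of $\FA$,
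the self-equivalences $\Theta_s\Theta_t\cdots$ and $\Theta_t\Theta_s\cdots$ of
$K^b(\CV)$ are isomorphic.
\item[(c)] In the graded setting, the self-equivalences $\CT_s\CT_t\cdots$ and
$\CT_t\CT_s\cdots$ of the $2$-category $\CK^b$ are isomorphic.
\end{itemize}
\end{thm}

\begin{proof}
The Cartan matrix of $\{s,t\}$ has finite type. In particular it is non-degenerate, so
$\nu\mapsto(\nu_s,\nu_t)$ embeds $\lambda+\BZ\alpha_s+\BZ\alpha_t$ in its weight
lattice. The part of the rank two $2$-category supported on that coset maps to $\FA$.
This $2$-functor preserves Rickard complexes, and it preserves degrees in the graded
setting. So (a) follows from Proposition \ref{pr:rank2}, and (b) follows by evaluation.

Let $\Phi_1,\Phi_2$ be the two products of Rickard complexes and let $\CT_1,\CT_2$ be
the two products of symmetries. By (a) and Theorem \ref{th:T}, we have isomorphisms
$$\CT_1(Y)\Phi_1\cong\Phi_1Y\cong\Phi_2Y\cong\CT_2(Y)\Phi_2\cong\CT_2(Y)\Phi_1,$$
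natural in $Y$ and compatible with composition. Proposition \ref{pr:ff}(b) gives (c).
\end{proof}

\subsection{Coherence}\label{se:coh}
Given a sequence $\mathbf i$ of elements of $I$, let $\Theta_{\mathbf i}$ be the
corresponding product. The next proof follows Rouquier's method for complexes of
Soergel bimodules \cite{Rou2}.

\begin{prop}
Assume that we are in the graded setting, that $k$ is a field and that the simple roots
are linearly independent. For $\lambda$ in the Tits cone, and for $\mathbf i,\mathbf j$
representing the same positive braid, there are isomorphisms
$\gamma_{\mathbf i,\mathbf j}:\Theta_{\mathbf i}\un_\lambda\iso\Theta_{\mathbf j}\un_\lambda$
that form a transitive system compatible with concatenation.
\end{prop}

\begin{proof}
Let $\Lambda\in W\lambda$ be dominant. By (P4) and (P6), for each $\nu\in W\Lambda$ the
category $K^b(\CL(\Lambda)_\nu)$ has a unique indecomposable object $V_\nu$ up to
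shifts, and $\End(V_\nu)=k$. Fix isomorphisms from each $\Theta_sV_\nu$ to a shift of
$V_{s(\nu)}$. Composing them gives an isomorphism $\theta_{\mathbf i}$ from
$\Theta_{\mathbf i}V_\lambda$ to a shift of some $V_\nu$.

By Theorem \ref{th:braid}, $\Theta_{\mathbf i}\un_\lambda$ and
$\Theta_{\mathbf j}\un_\lambda$ are isomorphic. By Proposition \ref{pr:ff}(b) and (P2),
the isomorphism is unique up to $k^\times$. So there is exactly one isomorphism
$\gamma_{\mathbf i,\mathbf j}$ with
$\theta_{\mathbf j}\circ\gamma_{\mathbf i,\mathbf j}(V_\lambda)=\theta_{\mathbf i}$.
Both compatibilities follow from this uniqueness.
\end{proof}

In finite type, the Tits cone contains all weights, and an action of the braid monoid
by equivalences extends to the braid group \cite{De}. So, for $k$ as in the proposition,
the braid group acts on $K^b(\CV)$ in the strong sense of a monoidal functor.

\subsection{Control from $K_0$}
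\begin{cor}\label{co:K0}
Let $k$ be a field that is a $\Bk$-algebra. Let $\CV=\bigoplus_\lambda\CV_\lambda$ be a
$k$-linear abelian category whose objects have finite length and whose simple objects
have endomorphism ring $k$. Let $(E_s,F_s)$, $s\in I$, be adjoint pairs of exact
functors shifting weights by $\pm\alpha_s$, with dots and crossings that satisfy the
quiver Hecke relations. Assume that $F_s$ is isomorphic to a left adjoint of $E_s$, and
that these functors make $K_0(\CV)$ an integrable $\Gg$-module with weight spaces
$K_0(\CV_\lambda)$.

Then $s\mapsto\Theta_s$ defines a morphism from the braid group of $W$ to the group of
isomorphism classes of self-equivalences of $D^b(\CV)$.
\end{cor}

\begin{proof}
By \cite[Theorem 5.27]{Rou}, $\CV$ is an integrable $2$-representation. We apply (P6)
and Theorem \ref{th:braid}, and we use the exactness of $E_s$ and $F_s$ to pass to the
derived category.
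\end{proof}

\begin{rem}
The hypothesis on the left adjoint cannot be removed from Rouquier's criterion, even
for $\mathfrak{sl}_2$. Let $A$ be the algebra with radical square zero whose quiver has
a loop $y$ at the vertex $1$ and arrows $1\rightleftarrows2$. Let $e$ be the idempotent
at $1$, so that $eAe=k[y]/(y^2)$. Take finite-dimensional vector spaces in weights
$\pm2$ and finite-dimensional $A$-modules in weight $0$. Let $E$ be $Ae\otimes_k-$ on
weight $-2$ and $M\mapsto eM$ on weight $0$. Its right adjoint $F$ is exact.

Let the dot act by $y$ on the first functor and by $-y$ on the second. Then
$T=\pm\,d/dy$, with the appropriate sign, satisfies the nil Hecke relations on
$E^2(k)=eAe$. The modules $Ae$ and $(eA)^*$ have the same composition factors, so
$\mathfrak{sl}_2$ acts on $K_0$. However, $EF$ and $FE$ send the simple module at $1$ to
$Ae$ and $(eA)^*$ respectively. These are not isomorphic, since only the second has a
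simple socle.
\end{rem}

\end{document}
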